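\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathds{Z}}
\newcommand{\PP}{\mathds{P}}
\newcommand{\E}{\mathds{E}}
\newcommand{\G}{\mathds{G}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\title[Superdiffusivity of the ``true'' self-avoiding random walk]{Superdiffusivity of the ``true'' self-avoiding random walk with site repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

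\begin{document}

\begin{abstract}
In 1983, Amit, Parisi and Peliti defined the ``true'' self-avoiding random walk, which jumps to a neighboring site with a weight $e^{-\beta\ell}$, where $\ell$ is the number of its earlier visits to that site. On $\Z$ it is predicted to be superdiffusive, with exponent $2/3$. This is known for variants whose local times form a Markov chain in the space variable, a property the original walk lacks. We prove that the original walk, started with no local time, is superdiffusive for \emph{every} $\beta>0$: for any $\nu<5/9$, almost surely, it spends all but a vanishing fraction of its first $n$ steps at distance more than $n^\nu$ from the origin. The proof rests on an estimate of Ray-Knight type, showing that the local times are nearly flat and have locally Gaussian increments. We obtain it from a monotonicity property of the walk and from an entropy inequality whose weights depend on the local times.
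\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Self-repelling random walks}

The \emph{``true'' self-avoiding random walk} was proposed by Amit, Parisi and Peliti \cite{APP} as a model of a walker pushed away from its own past. At each step the walker jumps to a neighboring site, with a weight that decreases exponentially with the number of earlier visits to that site, called its \emph{local time}. Physicists predicted that on $\Z$ this repulsion makes the walk \emph{superdiffusive}, with a displacement of order $n^{2/3}$ after $n$ steps (see the review \cite{PP}).

The rigorous theory was built on modifications of this rule. Tóth \cite{Toth} replaced the local times of the sites by those of the edges. The profile of the local times, taken when one of them reaches a given level, is then a Markov chain in the space variable. This is the \emph{Ray-Knight approach}. It gives the exponent $2/3$, and it led to the construction of the limit process by Tóth and Werner \cite{TW}. Convergence of the trajectories was proven by Kosygina and Peterson \cite{KP} (see also \cite{KMMP}). The same approach applies to a continuous-time walk with site repulsion \cite{TV11}. Outside its scope, Tarrès, Tóth and Valkó \cite{TTV} obtained superdiffusive bounds for a related diffusion, by starting it from a stationary random profile.

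Superdiffusivity is not an automatic effect of repulsion. Tóth and Vető \cite{TV08} showed that if one uses \emph{directed} edges, the profile of the local times becomes a deterministic triangle, and the walk is confined to the scale $\sqrt n$. The fluctuations around this triangle were found by Marêché \cite{Mareche}, and the trajectory was studied in \cite{MPV,MM}. The behavior of such a walk is therefore sensitive to its exact rule, and the results above do not tell us what the original one does.

\subsection{The ``true'' self-avoiding random walk with site repulsion}

Let $\beta>0$. We set $X_0=0$ and $\ell(n,x)=|\{0\le k<n\,|\,X_k=x\}|$. The walk of \cite{APP} is defined by
\begin{equation}\label{eq_rule}
\PP(X_{n+1}=X_n\pm1\,|\,X_0,\dots,X_n)=\frac{e^{-\beta\ell(n,X_n\pm1)}}{e^{-\beta\ell(n,X_n+1)}+e^{-\beta\ell(n,X_n-1)}}.
\end{equation}
The choice made at $x$ depends on the number of visits to $x+1$, hence on the choices made at $x+1$, which depend in turn on those made at $x$ and $x+2$. This is why the Ray-Knight approach fails. In the phase diagram of Erschler, Tóth and Werner \cite{ETW}, the walk \eqref{eq_rule} is one of two critical cases left open. It lies on the boundary between the conjectured $n^{2/3}$ phase and a phase in which the walk is expected to be slowed down by traps of its own making. We know of no earlier proof that it is superdiffusive, for any value of $\beta$.

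\subsection{Results}

Our main result is the following.

\begin{theorem}\label{thm_main}
For any $\beta>0$ and $\nu<5/9$, almost surely,
\[
\lim_{n\to+\infty}\frac1n\,\big|\{0\le k<n\,:\,|X_k|\le n^\nu\}\big|=0.
\]
In particular, almost surely $\max_{k\le n}|X_k|\ge n^\nu$ for $n$ large enough, and $\frac1n\sum_{k<n}\E(X_k^2)\ge n^{2\nu}$ for $n$ large enough.
\end{theorem}

It comes from a bound on the local times, which excludes the triangle of \cite{TV08}.

\begin{theorem}\label{thm_local}
For any $\beta>0$ and $\nu<5/9$, almost surely, $\max_{|x|\le n^\nu}\ell(n,x)\le n^{1-\nu}$ for $n$ large enough.
\end{theorem}

We deduce this bound from a substitute for the Ray-Knight theorem. To state it, we confine the walk to a very large interval $\Lambda=\{-N,\dots,N\}$. The \emph{reflected walk} follows \eqref{eq_rule} at the sites $|z|<N$, jumps to $\pm(N-1)$ from $\pm N$, and each of its visits to $\pm N$ adds $2$ to the local time there. Its first $N$ steps have the law of those of the walk on $\Z$. We denote by $h_n$ its local time profile before time $n$, and by $\gamma$ the probability distribution on $\Z$ with $\gamma(a)$ proportional to $e^{-\beta a^2/2}$.

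\begin{theorem}\label{thm_RK}
Let $\beta>0$ and $0<\delta<1/16$. For an integer $u$, set $N=u^3$ and $R=\lfloor u^{5/4-4\delta}\rfloor$. There exists $C=C(\beta,\delta)$ so that for $u$ large enough, there is a deterministic site $x_0\in[-2R,-R]$ with the following properties, where $\tau$ is the time of the $(5u+1)$-th visit of the reflected walk to $x_0$.
\begin{enumerate}
\item[(i)] With probability at least $1-Cu^{-\delta}$, we have $4u\le h_\tau(y)\le6u$ for all $|y|\le R$.
\item[(ii)] Let $1\le L\le u^{1/2-4\delta}$. The total variation distance between $\gamma^{\otimes L}$ and the law of $(h_\tau(y+i)-h_\tau(y+i-1))_{1\le i\le L}$, averaged over $-R<y\le R-L$, is at most $Cu^{-\delta/2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
These results fall short of the full prediction. We do not reach the exponent $2/3$, and we prove no upper bound on the displacement, nor recurrence. The exponent $5/9$ arises as follows. We show that at height $u$ the profile has a relative entropy of at most about $u^{-1/2}$ per site, hence a slope of at most about $u^{-1/4}$. It thus has width at least $u^{5/4}$ and takes a time at least $u^{9/4}$ to build. We expect $u^{-1/2}$ to be the true order of the entropy, in which case a further idea is needed to go beyond $5/9$.
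\end{remark}

\subsection{Proof ideas}

Up to a shift on the edge the walker has just crossed, i.i.d. increments with law $\gamma$ are invariant for the profile. This is a case of the computation in \cite[Section 2.5]{ETW}. On an interval of length $R$, the empty profile has a relative entropy of order $R$ with respect to this measure, which is enough to pay for a triangle. We therefore have to show that this entropy is lost as the local times grow. There are two obstacles.

The first is that the alternating sum of the increments is conserved, so it relaxes slowly. We control it by a monotonicity property. Favoring the even edges at one site favors them everywhere, which lets us bound the walk by a stationary one conditioned on an event of \emph{polynomial} probability. Monotone couplings of this kind were used for vertex-reinforced walks in \cite{Tarres,BSS}. Because the interaction is repulsive here, the order has to alternate with the parity of the site.

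The second obstacle is that entropy production only gives information on a \emph{typical} visit to a site, whereas the profile is made of \emph{last} visits. To go from one to the other, we split the entropy into the conditional entropies of each increment given everything on its left. We then give the term of site $y$ a weight that depends on $y$ and on the local time at $y$. Up to errors that involve only typical visits, the weighted sum decreases. These errors are in turn bounded by a small multiple of the entropy production in a slightly larger region, and we iterate. The use of entropy production goes back to Guo, Papanicolaou and Varadhan \cite{GPV}, its localization by spatial weights to Fritz \cite{Fritz}, and the splitting into conditional entropies is familiar from Lu and Yau \cite{LY}.

\subsection{Organization of the paper}

In Section \ref{sec_gradient}, we describe the invariant measure and the densities of the walk with respect to it. In Section \ref{sec_conserved}, we control the conserved quantity. Section \ref{sec_entropy} contains the weighted entropy inequality, and Section \ref{sec_local} the bound on its error terms. The three theorems are proven in Section \ref{sec_conclusion}.

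In what follows, $X$ is the reflected walk, $\beta,\delta,N,R$ are as in Theorem \ref{thm_RK}, and $u$ is large. We set
\[
K=(\log u)^{2/3},\qquad M=u^{1/4}K^2,\qquad L_\lambda=\lceil4M/\lambda\rceil,
\]
and we let $m$ be a multiple of $L_K$ in $[u^{1/2-\delta},2u^{1/2-\delta}]$. The constants $c,C>0$ depend only on $\beta$ and $\delta$. A quantity is \emph{negligible} if it is $O(u^{-p})$ for every $p$. We write $a\lesssim b$ if $a$ is at most $u^{o(1)}b$ plus a negligible term. Both notions are uniform in the sites and other parameters involved. We will often use that $e^{CK}=u^{o(1)}$ and that $e^{-cK^2}$ is negligible.

\section{The gradient of the local times}\label{sec_gradient}

Our goal in this section is to put the walk in a form where the invariant measure is a product. We call $\{y-1,y\}$ the \emph{edge $y$}. A \emph{state} is a triple $s=(h,z,\sigma)$ with $h\in\Z^\Lambda$, $\sigma=\pm1$ and $z,z-\sigma\in\Lambda$. It describes a walker arriving at $z$ in the direction $\sigma$, with profile $h$. The \emph{edge of $s$} is the edge just crossed, that is $e=z$ if $\sigma=+$ and $e=z+1$ if $\sigma=-$. The \emph{gradient} and the \emph{weight} of $s$ are
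\[
g(y)=h(y)-h(y-1)+\sigma\1_{\{y=e\}}\quad(-N<y\le N),\qquad\pi(s)=\prod_y\gamma(g(y)).
\]
The states $s_n=(h_n,X_n,\sigma_n)$, where $\sigma_n=X_n-X_{n-1}$ and $\sigma_0=+$, form a Markov chain. Their gradients are denoted by $g_n$. For $|z|<N$, the chain goes from $(h,z,\sigma)$ to $(h+\1_z,z\pm1,\pm)$ with probability
\[
p_\pm(h,z)=\big(1+e^{\pm\beta(h(z+1)-h(z-1))}\big)^{-1}.
\]

\begin{lemma}\label{lem_basic}
Let $|z|<N$. The states $(h,z,\sigma)$ and $(h+\1_z,z+\sigma,\sigma)$ have the same gradient. The gradient of $(h,z,-)$ is that of $(h,z,+)$ minus $\1_z+\1_{z+1}$, and
\[
\pi(h,z,\sigma)=p_\sigma(h,z)\big(\pi(h,z,+)+\pi(h,z,-)\big).
\]
A step from $\pm N$ does not change the gradient.
\end{lemma}

\begin{proof}
Let $a=h(z)-h(z-1)$ and $b=h(z+1)-h(z)$. The pair $(g(z),g(z+1))$ equals $(a+1,b)$ for $(h,z,+)$ and for $(h+\1_z,z+1,+)$. It equals $(a,b-1)$ for $(h,z,-)$ and for $(h+\1_z,z-1,-)$. Hence $\pi(h,z,+)/\pi(h,z,-)=e^{-\beta(a+b)}=p_+/p_-$. At $\pm N$, adding $2$ to the local time compensates for the change of sign of $\sigma$.
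\end{proof}

It follows that $\pi$ is an invariant measure. The chain $(g_n,X_n,\sigma_n)$ thus has an invariant probability, under which $g$ is i.i.d. with law $\gamma$ and the directed edge is uniform. This probability charges every point, so from any initial state each site is visited infinitely often. Lemma \ref{lem_basic} also shows that for the stationary chain, given the trajectory from time $n+1$ on, $\sigma_n$ has law $p_\pm(h_n,X_n)$ when $|X_n|<N$.

The gradient changes only when the walker turns back. For $|y|<N$, let $a_n(y)=\frac12\sum_{k<n,\,X_k=y}(\sigma_{k+1}-\sigma_k)$. It differs by at most $1$ from the number of exits from $y$ to the right minus the number of exits to the left. We have $g_n(y)-g_0(y)=a_n(y-1)+a_n(y)$ for $-N+1<y<N$, hence the conservation law
\begin{equation}\label{eq_cons}
\sum_{i=y+1}^{y'}(-1)^i(g_n(i)-g_0(i))=(-1)^{y'}a_n(y')-(-1)^ya_n(y).
\end{equation}

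Let $\G(\Phi)=\E\sum_{n\ge0}\Phi(s_n)$ be the occupation measure of the walk started with no local time, and let $G(s)$ be the mass it gives to $s$. A state can only be reached at one time, which is determined by $h$. The invariance of $\pi$ therefore yields
\begin{equation}\label{eq_crude}
G(s)\le\pi(s)/\pi(s_0)\le e^{CN}\pi(s).
\end{equation}

We will need the marginals of $G$. Let $h^y$ be the restriction of $h$ to $\{-N,\dots,y\}$. For $z\le y$, let $G_y(h^y,z,\sigma)$ be the sum of $G(h,z,\sigma)$ over the values of $h$ to the right of $y$. We set $\pi_y=\prod_{i\le y}\gamma(g(i))$ and $F_y=G_y/\pi_y$, so that $F_y\le e^{CN}$.

\begin{lemma}\label{lem_marg}
Let $|y|<N$. In (i) and (ii) the sums are over $h(y+1)$.
\begin{enumerate}
\item[(i)] If $z\le y$, then $F_y(h^y,z,\sigma)=\sum\gamma(g(y+1))F_{y+1}(h^{y+1},z,\sigma)$.
\item[(ii)] If $h^y\ne0$, then $F_y(h^y,y,-)=\sum\gamma(g(y+1))F_{y+1}(h^{y+1},y+1,+)$.
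\item[(iii)] If $-N<z<y$ and $h^y+\1_z\ne0$, then for both signs
\[
F_y(h^y+\1_z,z\pm1,\pm)=\bar F_y(h^y,z):=\sum_\sigma p_\sigma(h,z)F_y(h^y,z,\sigma).
\]
A step from $-N$ does not change $F_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) is the definition. For (ii), each excursion to the right of $y$ begins with a step to $y+1$, ends with an arrival at $y$ from the right, and leaves $h^y$ unchanged. For (iii), we have $G_y(h^y+\1_z,z\pm1,\pm)=p_\pm\sum_\sigma G_y(h^y,z,\sigma)$, and $\pi_y$ satisfies the same relation by Lemma \ref{lem_basic}. The conditions on $h^y$ only serve to exclude the initial state.
\end{proof}

\section{Control of the conserved quantity}\label{sec_conserved}

We say that a state is \emph{regular} if for every $|x|\le N/4$ with $h(x)\le9u$, we have
\[
\Big|\sum_{i=y+1}^{y'}(-1)^ig(i)\Big|\le M\qquad\text{for all }x-m\le y<y'\le x+m.
\]
In particular $|g|\le M$ near such an $x$. The aim of this section is to show that the other states can be ignored.

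\begin{proposition}\label{prop_regular}
For $|x|\le N/4$, the quantity $\G\big((1+\max|g|)^3;\ s\text{ not regular},\ h(x)\le9u\big)$ is negligible.
\end{proposition}

\begin{lemma}\label{lem_current}
Outside an event of negligible probability, $|a_n(y)|\le M/10$ for all $|y|\le N/2$ and all $n$ such that $h_n(y)\le10u$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_regular} given Lemma \ref{lem_current}]
Assume the bounds of Lemma \ref{lem_current} hold and $h_n(x)\le9u$. Consider a time before $n$ at which all the local times in $[x-m,x+m]$ are at most $10u$. By \eqref{eq_cons}, the alternating sums in this interval are then at most $1+M/5$, so these local times are in fact at most $9u+mM<10u-1$. By induction this holds up to time $n$. Thus all the states visited are regular.

By \eqref{eq_crude}, the states with $h(x)\le9u$ and $\max|g|>N$ contribute at most $e^{CN-cN^2}$. The other states with $h(x)\le9u$ can only be visited before time $CN^3$. They contribute at most $CN^6$ times the probability of the exceptional event.
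\end{proof}

To prove Lemma \ref{lem_current}, we compare $X$ with a walk that has an initial profile. Each site $|y|<N$ touches one even edge and one odd edge. Let $b(-N),\dots,b(N+1)$ be integers, and let $X'$ be the reflected walk started at $0$ with the profile
\[
h'_0(y)=b(y)+b(y+1).
\]
We count exits as if each edge $e$ had already been crossed $b(e)$ times in each direction. For $k\ge h'_0(y)$, let $A'_y(k)$ be the number of exits from $y$ through its even edge when the local time at $y$ is $k$. The number of exits through the odd edge is then $\bar A'_y(k)=k-A'_y(k)$. We define $A_y,\bar A_y$ likewise for $X$, which corresponds to $b=0$.

We construct both walks from the same i.i.d. uniform variables $U_{y,k}$. A walk at $y$ with local time $k$ takes the even edge if and only if $U_{y,k}$ is less than the probability of doing so.

\begin{lemma}\label{lem_monotone}
If $(-1)^eb(e)\ge0$ for all $e$, then $A_y(k)\le A'_y(k)$ for all $|y|<N$ and all $k\ge\max(0,h'_0(y))$.
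\end{lemma}

\begin{proof}
If $k=\max(0,h'_0(y))$ and $e$ is the even edge at $y$, then $A'_y(k)\ge b(e)\ge k\ge A_y(k)$. We continue by induction on the steps of $X$. Consider the step of $X$ from $y$ with local time $k\ge\max(0,h'_0(y))$. There is nothing to prove unless $A_y(k)=A'_y(k)$, which we assume. Let $h$ and $h'$ be the profiles of the two walks when each of them is at $y$ with local time $k$. Let $y_1$ and $y_2$ be the neighbors of $y$ across the even and the odd edge. It is enough to prove that $h'(y_1)\le h(y_1)$ and $h'(y_2)\ge h(y_2)$.

The two walks have the same starting point and the same number of exits from $y$ towards $y_i$. Hence they have the same number $q_i\ge0$ of exits from $y_i$ towards $y$. Assume first that $|y_i|<N$. If $y_i$ has been visited, its last exit was towards $y$. So for each walk, the local time at $y_i$ is the smallest one for which the number of exits towards $y$ equals $q_i$.

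Let $k_1=h(y_1)$. If $k_1<h'_0(y_1)$, we would have $q_1\le k_1<h'_0(y_1)\le b(e)\le q_1$, which is absurd. The induction hypothesis thus gives $A'_{y_1}(k_1)\ge A_{y_1}(k_1)=q_1$, hence $h'(y_1)\le k_1$.

Let $k_2=h'(y_2)$, so that $k_2=A'_{y_2}(k_2)+q_2\ge0$. If $k_2<h(y_2)$, the induction hypothesis gives $\bar A_{y_2}(k_2)\ge\bar A'_{y_2}(k_2)=q_2$, which contradicts the minimality of $h(y_2)$.

Finally, if $y_i=\pm N$, then $h(y_i)=2q_i$ and $h'(y_i)=2q_i+b(e'')-b(e')$. Here $e'$ is the edge between $y$ and $y_i$, and $e''\in\{-N,N+1\}$ has the opposite parity. The difference $b(e'')-b(e')$ has the required sign.
\end{proof}

We now bound $a_n$ for a stationary walk, using a forward and a backward martingale as in \cite{LZ}.

\begin{lemma}\label{lem_stationary}
Let $X'$ start from a state $(h'_0,0,+)$ whose gradient is i.i.d. with law $\gamma$, and let $|y_0|\le N/2$. Outside an event of negligible probability, $|a'_n(y_0)|\le4Ku^{1/4}$ for all $n$ such that $X'$ has visited $y_0$ at most $10u$ times before time $n$.
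\end{lemma}

\begin{proof}
The initial law is the invariant probability conditioned on an event of probability $1/(4N)$, so we may work with the stationary chain. We drop the primes. Since $\gamma$ is symmetric and sub-Gaussian, outside a negligible event we have
\begin{equation}\label{eq_static}
\Big|\sum_{i=y+1}^{y'}(-1)^ig_n(i)\Big|\le K\sqrt{y'-y}\qquad\text{for all }y<y'\text{ and }n\le N^3.
\end{equation}
In particular, up to time $N^3$ the numbers of visits to $y$ and to $y_0$ differ by at most $2(K+1)|y-y_0|$. Hence the times $n$ of the statement are smaller than $N^3$. Moreover, if $L=\lceil\sqrt u\,\rceil$ and $J=\{y_0+1,\dots,y_0+L\}$, there are at most $11uL$ visits to $J$ before such a time.

Let $\psi(y)=(-1)^y\1_{\{y\in J\}}$ and $\mu_k=(p_+-p_-)(h_k,X_k)$. Then
\[
\Psi_n:=\sum_{y\in J}(-1)^ya_n(y)=\frac12\sum_{k<n}\psi(X_k)(\sigma_{k+1}-\mu_k)-\frac12\sum_{k<n}\psi(X_k)(\sigma_k-\mu_k).
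\]
The first sum is a martingale. For fixed $n$, the second is a martingale when read from $k=n-1$ down to $k=0$. Their increments are bounded and vanish unless $X_k\in J$, an event that is predictable in both directions of time. By Azuma's inequality, the probability that $|\Psi_n|>K\sqrt{uL}$ with at most $11uL$ visits to $J$ is at most $4e^{-cK^2}$. We sum this over $n\le N^3$. Outside these events, \eqref{eq_cons} and \eqref{eq_static} give $|a_n(y_0)|\le|\Psi_n|/L+2K\sqrt L\le4Ku^{1/4}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_current}]
Fix $|y_0|\le N/2$. Let $g'_0$ be i.i.d. with law $\gamma$ and independent of the $U_{y,k}$. We define $b$ by
\[
b(y_0)=b(y_0+1)=0,\qquad b(y+1)-b(y-1)=g'_0(y)-\1_{\{y=0\}}.
\]
Then $(h'_0,0,+)$ has gradient $g'_0$. The event $\mathcal O$ that $(-1)^eb(e)\ge0$ for all $e$ asks four independent random walks of at most $N$ steps to keep a given sign. All their steps are symmetric except one, which is $0$ with probability $\gamma(1)$. A symmetric walk stays nonnegative for $N$ steps with probability at least $cN^{-1/2}$ \cite[Chapter XII]{Feller}, so $\PP(\mathcal O)\ge cN^{-2}$.

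Let $\mathcal B$ be the event that $2A_{y_0}(k)-k>4Ku^{1/4}+1$ for some $k\le10u$. It is independent of $\mathcal O$. By Lemma \ref{lem_monotone}, $\mathcal B\cap\mathcal O$ is contained in the exceptional event of Lemma \ref{lem_stationary}. Hence $\PP(\mathcal B)$ is negligible. Exchanging the roles of even and odd edges bounds $k-2A_{y_0}(k)$ in the same way. We conclude with a union bound on $y_0$.
\end{proof}

\section{A weighted entropy inequality}\label{sec_entropy}

In this section we bound both the entropy production and the entropy of the profile by quantities that involve only typical visits. We first define these objects.

For a state $(h,z,\sigma)$ charged by $\G$, we set $Z^y=\log F_y(h^y,z,\sigma)$ if $z\le y$, and $Z^y=\log F_y(h^y,y,-)$ if $z>y$. Thus $Z^y$ only changes when the walker steps from a site $z\le y$. Let $\zeta^y=Z^{y+1}-Z^y$. Consider $\G$ on the states whose edge is at most $y+1$, other than the initial state. By Lemma \ref{lem_marg}(i) and (ii),
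\begin{equation}\label{eq_density}
\text{given $(h^y,z,\sigma)$, the law of $g(y+1)$ has density $e^{\zeta^y}$ with respect to $\gamma$.}
\end{equation}
We denote by $\kappa_y\ge0$ the relative entropy of this law with respect to $\gamma$, that is the conditional mean of $\zeta^y$. Since the density is at most $1/\gamma$,
\begin{equation}\label{eq_kappa}
\kappa_y\le C\,\G\big(1+g(y+1)^2\,\big|\,h^y,z,\sigma\big).
\end{equation}

Let $\G_z$ be the restriction of $\G$ to the visits to $z$. For $-N<z<y$, Lemma \ref{lem_marg}(iii) shows that a step from $z$ lowers $Z^y$ by
\[
d_y=\log F_y(h^y,z,\sigma)-\log\bar F_y(h^y,z).
\]
By Lemma \ref{lem_basic}, $d_y=\log(q_\sigma/p_\sigma)$, where $q$ is the conditional law of $\sigma$ given $h^y$ under $\G_z$. Hence $H_y:=\G_z(d_y\,|\,h^y)$ is the relative entropy of $q$ with respect to $p$. As $p$ depends only on $h^{z+1}$, convexity yields
\begin{equation}\label{eq_convex}
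\G_z(d_{y+1}-d_y\,|\,h^y)=\G_z(H_{y+1}\,|\,h^y)-H_y\ge0.
\end{equation}
For a rectangle $Q$ of pairs (site, local time), we define the \emph{entropy production} in $Q$ by
\[
\cD_z(Q)=\sup_{y\ge z}\G_z\big(H_{y+1};\ (i,h(i))\in Q\text{ for }z-1\le i\le y\big),\qquad\cD(Q)=\sum_z\cD_z(Q).
\]

Let $\omega:\Lambda\times\Z\to[0,1]$ vanish outside $[-4R,4R]\times[2u,8u]$. We write $\omega_y=\omega(y,h(y))$ and
\[
\cS=\sum_y\omega_y\zeta^y,\qquad\cR(\omega)=\sum_z\G\big(|\omega_z-\omega_{z-1}|\,\kappa_z;\ e\in\{z,z+1\}\big).
\]

\begin{proposition}\label{prop_entropy}
\begin{enumerate}
\item[(i)] If $\omega=1$ on $Q$, then $\cD(Q)\le\cR(\omega)$.
\item[(ii)] If $\omega(y,\cdot)=0$ for $y<x_0$, and $\tau$ is the time of the $(5u+1)$-th visit to $x_0$, then $\E(\cS(s_\tau))\le\cR(\omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The idea is to compute the change of $\cS$ in one step. Steps from $\pm N$ do not change it. Consider a step from $|z|<N$, and mark with a hat the values after the step. Among the weights only $\omega_z$ changes, and $\hat Z^z-Z^z=-d_{z+1}-(\hat\zeta^z-\zeta^z)$. Therefore
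\begin{equation}\label{eq_step}
\hat\cS-\cS=-\Big[\omega_{z-1}d_{z+1}+\sum_{y>z}\omega_y(d_{y+1}-d_y)\Big]+(\hat\omega_z-\omega_{z-1})\hat\zeta^z-(\omega_z-\omega_{z-1})\zeta^z.
\end{equation}
Each term is absolutely summable over the steps in expectation. Indeed $F_y|\log F_y|$ is bounded, and the states on which one given local time lies in $[2u,8u]$ have finite total weight.

The states just before and just after a step from $z$ are those whose edge is $z$ or $z+1$. By \eqref{eq_density}, the last two terms of \eqref{eq_step}, summed over all the steps, thus have expectation at most $\cR(\omega)$.

We now bound the bracket from below. Let $\chi_y$ be the indicator that $(i,h(i))\in Q$ for $z-1\le i\le y$. It is a function of $h^y$, it is non-increasing in $y$, and $\chi_y\le\omega_y$, $\chi_z\le\omega_{z-1}$. By \eqref{eq_convex}, for any $y_1\ge z$ the integral of the bracket under $\G_z$ is at least
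\[
\G_z\Big(\chi_zH_{z+1}+\sum_{y=z+1}^{y_1}\chi_y(H_{y+1}-H_y)\Big)\ge\G_z(\chi_{y_1}H_{y_1+1}),
\]
where we summed by parts and used $H_y\ge0$. So this integral is at least $\cD_z(Q)$. Since $\cS$ vanishes at time $0$ and at all large times, summing \eqref{eq_step} over all the steps gives (i).

For (ii), we sum only over the steps before $\tau$. Whether a step from $z$ occurs before $\tau$ is determined by $z$ and $h(x_0)$. Every nonzero term of \eqref{eq_step} is conditioned above on a profile that includes the site $x_0$. Hence the bracket still has a nonnegative integral, and the last two terms still contribute at most $\cR(\omega)$.
\end{proof}

We will use (i) on nested rectangles. Let $r_0=2\lceil2/\delta\rceil$. For $0\le r\le r_0$, we set $Q_r=J_r\times I_r$, where
\[
J_r=\big[-(3+r/r_0)R,\,(3+r/r_0)R\big],\qquad I_r=\big[(3-r/r_0)u,\,(7+r/r_0)u\big].
\]
We also set
\[
\cI_z(I)=\G\big((1+|g(z)|)\,\kappa_z;\ e\in\{z,z+1\},\ h(z-1)\in I\big),\qquad\cI(Q_r)=\sum_{z-1\in J_r}\cI_z(I_r).
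\]
Since $R\ge u$, we can choose $\omega$ equal to $1$ on $Q_r$, equal to $0$ outside $Q_{r+1/2}$, and with Lipschitz constant $C/u$. Then $|\omega_z-\omega_{z-1}|\le C(1+|g(z)|)/u$. Moreover, if $\omega_z\ne\omega_{z-1}$, either $(z-1,h(z-1))\in Q_{r+1}$ or $|g(z)|>M$. The second case has a negligible contribution by \eqref{eq_kappa} and Proposition \ref{prop_regular}. We obtain, for $r\le r_0-1$,
\begin{equation}\label{eq_DI}
\cD(Q_r)\lesssim u^{-1}\,\cI(Q_{r+1}).
\end{equation}

\section{Local equilibrium at typical visits}\label{sec_local}

The goal of this section is the following converse of \eqref{eq_DI}.

\begin{proposition}\label{prop_local}
For $r\le r_0-1$, we have $\cI(Q_r)\lesssim u^{1-\delta}\,\cD(Q_{r+1})+Ru^{1/2+2\delta}$.
\end{proposition}

We fix $r$ and write $\cD_e=\cD_e(Q_{r+1})$. Let $x$ be a site, $4\le L\le m$, and $I$ an interval. We assume that $Q_{r+1}$ contains every $(y,k)$ with $x\le y\le x+L$ and $k$ within distance $3Mm$ of $I$. We study the gradient on the \emph{block} $B=\{x+1,\dots,x+L\}$, and we set $\cE=\sum_{e\in B}\cD_e$.

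For $g\in\Z^B$, let $\gamma(g)=\prod_{y\in B}\gamma(g(y))$. We denote by $\langle\,\cdot\,\rangle$ the sum over $g\in\Z^B$ and over the $h^x$ with $h(x)\in I$, with the weight $\gamma(g)\prod_{y\le x}\gamma(h(y)-h(y-1))$. For $x<e\le x+L+1$, we define $v_{e,\sigma}(h^x,g)\ge0$ by
\[
\langle v_{e,\sigma}^2\,\Phi\rangle=\G\big(\Phi(h^x,g);\ \text{the edge is $e$, the direction is $\sigma$},\ h(x)\in I\big).
\]
In other words, $v_{e,\sigma}^2$ is $F_{x+L+1}$ averaged over $g(x+L+1)$ with the law $\gamma$. We omit $h^x$ from the notation. By Proposition \ref{prop_regular}, $\langle v_{e,\sigma}^2\rangle\le Cu$, and the configurations in which an alternating sum over an interval of $B$ exceeds $M$ have a negligible mass. By Lemmas \ref{lem_basic} and \ref{lem_marg},
\begin{equation}\label{eq_flip}
v_{e+1,+}(g)=v_{e,-}(g-\1_e-\1_{e+1})\quad(x<e<x+L),\qquad v_{x+L+1,+}=v_{x+L+1,-}=:v.
\end{equation}

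\subsection{Moving the walker and the gradient}

Let $\cA=\{g:\max|g|\le2M\}$. We first show that $v_{e,\sigma}$ hardly depends on $(e,\sigma)$.

\begin{lemma}\label{lem_walker}
For $e\in B$ we have $\langle(v_{e+1,\sigma}-v_{e,\sigma})^2;\cA\rangle\le\cD_e$. Consequently,
\[
\big\langle\max_{e,\sigma}(v_{e,\sigma}-v)^2;\cA\big\rangle\le2L\cE.
\]
\end{lemma}

\begin{proof}
Let $y=x+L+1$, fix $h^y$, and write $F_\sigma,\pi_\sigma,\bar F$ for $F_y(h^y,e,\sigma)$, $\pi_y(h^y,e,\sigma)$ and $\bar F_y(h^y,e)$. Since relative entropy dominates the squared Hellinger distance,
\[
H_y\sum_\sigma\pi_\sigma F_\sigma=\sum_\sigma\pi_\sigma F_\sigma\log(F_\sigma/\bar F)\ge\sum_\sigma\pi_\sigma\big(\sqrt{F_\sigma}-\sqrt{\bar F}\big)^2.
\]
Now $\bar F$ is the value of $F_y$ after the walker has gone through $e$ in the direction $\sigma$, which changes neither $g$ nor $h^x$. If $g\in\cA$ and $h(x)\in I$, all the pairs $(i,h(i))$ with $x\le i\le x+L$ are in $Q_{r+1}$. We sum over these configurations. Averaging over $g(y)$ can only decrease the left side of the first claim, by the triangle inequality in $\ell^2(\gamma)$. This gives the first claim. The second follows by the Cauchy-Schwarz inequality and \eqref{eq_flip}.
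\end{proof}

We now carry a unit of the conserved quantity across the block. For $y,w\in B$ and $\varepsilon=\pm1$, let
\[
T_wg=g-\varepsilon\1_y+\varepsilon(-1)^{w-y}\1_w,
\]
so that $T_yg=g$.

\begin{lemma}\label{lem_carry}
Let $y,y'\in B$, $\varepsilon=\pm1$ and $\theta>0$. Let $\mathcal B$ be a set of configurations $g$ such that $T_wg\in\cA$ and $\gamma(T_wg)\ge\theta\gamma(g)$ for all $w$ between $y$ and $y'$, both included. Then
\[
\big\langle(v-v\circ T_{y'})^2;\mathcal B\big\rangle\le CL\cE/\theta.
\]
\end{lemma}

\begin{proof}
We assume $y<y'$, the other case being symmetric. Let $\varepsilon_w=\varepsilon(-1)^{w-y}$, so that $T_{w+1}g=T_wg-\varepsilon_w(\1_w+\1_{w+1})$. By \eqref{eq_flip}, $v_{e,\varepsilon_w}(T_wg)=v_{e',\varepsilon_{w+1}}(T_{w+1}g)$ for some $e,e'\in\{w,w+1\}$. Setting $\nabla_w=\max_\sigma|v_{w+1,\sigma}-v_{w,\sigma}|$, we get
\[
\big|v_{y,\varepsilon}(g)-v_{y',\varepsilon_{y'}}(T_{y'}g)\big|\le\sum_{w=y}^{y'-1}\big(\nabla_w(T_wg)+\nabla_w(T_{w+1}g)\big).
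\]
We apply the Cauchy-Schwarz inequality and change variables, each $T_w$ being injective. Lemma \ref{lem_walker} then bounds the result. It also lets us replace the two functions on the left by $v$.
\end{proof}

\subsection{Control of large gradients}

A large value of the gradient could be spread over the block with a large gain in weight. Lemma \ref{lem_carry} thus shows that such values are rare.

\begin{lemma}\label{lem_tail}
\begin{enumerate}
\item[(i)] If $K\le\lambda\le M$ and $L=L_\lambda$, then $\langle v_{e,\sigma}^2;\max|g|\ge\lambda\rangle\lesssim L^2\cE$ for all $(e,\sigma)$.
\item[(ii)] If $L=m$, $x\in J_r$ and $I=I_r$, then $\langle v^2;\max|g|>K\rangle\lesssim(m+M^2)\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathcal C$ be the set where $\lambda\le\max|g|\le M$ and $|\sum_{w\in B}(-1)^wg(w)|\le M$. By Lemma \ref{lem_walker}, it is enough to bound $\langle v^2;\mathcal C\rangle$. Let $g\in\mathcal C$. Choose $y$ so that $\mu:=|g(y)|$ is maximal, let $\varepsilon$ be the sign of $g(y)$, and let $\phi(w)=\varepsilon(-1)^{w-y}g(w)$. We have $|\phi|\le\mu$ and $\sum_w\phi(w)\le M\le L\mu/4$. Hence at least $L/6$ edges $y'$ satisfy $\phi(y')\le\mu/2$.

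For such an edge, let $g_j=T_{y'}^jg$ for $0\le j\le j_0:=\lfloor K/8\rfloor$. Then
\[
\frac{\gamma(g_j)}{\gamma(g)}=e^{\beta j(\mu-\phi(y')-j)}\ge e^{\beta jK/4}.
\]
Moreover, for $j<j_0$ and all $w\in B$, we have $T_wg_j\in\cA$ and $\gamma(T_wg_j)\ge e^{-\beta K}\gamma(g_j)$, because $\phi\le\mu$. We write
\[
v(g)^2\le2v(g_{j_0})^2+2j_0\sum_{j<j_0}\big(v(g_j)-v(g_{j+1})\big)^2,
\]
average over the choices of $y'$, and sum over $g$. For given $(y,\varepsilon,y',j)$, the map $g\mapsto g_j$ is injective. Lemma \ref{lem_carry} therefore gives
\[
\langle v^2;\mathcal C\rangle\le\frac CL\sum_{y,\varepsilon,y'}\Big(e^{-\beta j_0K/4}\langle v^2\rangle+K^2e^{\beta K}L\cE\Big)\lesssim L^2\cE.
\]

(ii) We cut $B$ into blocks of length $L_K$. If $g\in\cA$ and $\max|g|>K$, then $|g|$ exceeds $K$ on one of them, say $\{x'+1,\dots,x'+L_K\}$, and
\[
v^2\le2v_{x'+1,+}^2+2\max_{e,\sigma}(v_{e,\sigma}-v)^2.
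\]
The last term contributes at most $4m\cE$ by Lemma \ref{lem_walker}. The first contributes twice the $\G$-mass of a set of states whose edge is $x'+1$ and whose gradient exceeds $K$ on the small block. For these states, $h(x')$ is within distance $3Mm$ of $I_r$. We apply (i) to the small block and to this larger interval, and we sum over $x'$. The total is $\lesssim L_K^2\cE\le M^2\cE$.
\end{proof}

\subsection{The law of one increment}

We now take $L=m$, $x\in J_r$ and $I=I_r$. We fix $h^x$ and $g(x+1)$. We describe the rest of the block by $a=g(x+2)$ and by $\xi_w=(-1)^{w-x}g(w)$ for $x+3\le w\le x+m$. Let
\[
V_{e,\sigma}(a)=\Big(\sum_\xi\gamma(\xi)\,v_{e,\sigma}(a,\xi)^2\Big)^{1/2},
\]
and define $V$ from $v$ in the same way. The next lemma says that $V_{e,\sigma}$ is nearly constant, hence that $a$ nearly has the law $\gamma$.

\begin{lemma}\label{lem_one}
For all $(e,\sigma)$, we have $\langle\mathrm{Var}_\gamma(V_{e,\sigma})\rangle\lesssim(m+M^2)\cE+uM^2/m^2$.
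\end{lemma}

\begin{proof}
The idea is to lower $a$ by one and to deposit the unit at a random edge, chosen so that the law of $\xi$ is almost preserved. By Lemma \ref{lem_walker} it is enough to treat $V$. Comparing $V(a)$ with $V(0)$, we get
\[
\mathrm{Var}_\gamma(V)\le CK^2\!\!\sum_{-K<a\le K}\!\!\gamma(a)\big(V(a)-V(a-1)\big)^2+2\sum_{|a|>K}\gamma(a)\big(V(a)^2+V(0)^2\big).
\]
The second sum is handled by Lemma \ref{lem_tail}(ii) and by the fact that $\sum_{|a|>K}\gamma(a)$ is negligible.

For the first sum, we introduce
\[
\alpha(k)=\frac1{\gamma(k)}\sum_{i\ge k}i\gamma(i),\qquad\tilde\alpha(k)=\frac1{\gamma(k)}\sum_{i>k}i\gamma(i).
\]
Since $\gamma$ is symmetric, these functions are positive, and they lie in $[e^{-CK},e^{CK}]$ for $|k|\le K+2$. They satisfy $\alpha(k)-\tilde\alpha(k)=k$ and $\gamma(k+1)\alpha(k+1)=\gamma(k)\tilde\alpha(k)$. Let $S(\xi)=\sum_w\alpha(\xi_w)$ and $\tilde S(\xi)=\sum_w\tilde\alpha(\xi_w)$, and define
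\[
\mu(\xi,w)=\frac{\gamma(\xi)\tilde\alpha(\xi_w)}{\tilde S(\xi)},\qquad\mu'(\xi,w)=\frac{\gamma(\xi)\tilde\alpha(\xi_w)}{S(\xi+\1_w)}.
\]
The law of $\xi$ under $\mu$ and the law of $\xi+\1_w$ under $\mu'$ are both the product of the $\gamma$'s. By the triangle inequality,
\begin{equation}\label{eq_stein}
\big(V(a)-V(a-1)\big)^2\le\sum_{\xi,w}\Big(\sqrt{\mu(\xi,w)}\,v(a,\xi)-\sqrt{\mu'(\xi,w)}\,v(a-1,\xi+\1_w)\Big)^2.
\end{equation}

We call a term \emph{good} if $|g(x+1)|\le K$, $\max|\xi|\le K+1$ and $|\sum_w\xi_w|\le M+1$. In the other terms, each of the two configurations has a gradient larger than $K$ or an alternating sum larger than $M$. Since $\gamma(a)\le e^{CK}\gamma(a-1)$, Lemma \ref{lem_tail}(ii) shows that their total contribution is $\lesssim(m+M^2)\cE$.

For a good term, $S(\xi+\1_w)-\tilde S(\xi)=\sum_i\xi_i+\alpha(\xi_w+1)-\alpha(\xi_w)$ and $\tilde S(\xi)\ge(m-2)e^{-CK}$. Hence $|\mu'/\mu-1|\le e^{CK}M/m$ and $\mu'\le e^{CK}\gamma(\xi)/m$. The term is therefore at most
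\[
\frac{e^{CK}}m\gamma(\xi)\big(v(a,\xi)-v(a-1,\xi+\1_w)\big)^2+e^{CK}\frac{M^2}{m^2}\mu(\xi,w)\,v(a,\xi)^2.
\]
For each $w$, we bound the first part by Lemma \ref{lem_carry}, with $y=x+2$, $y'=w$, $\varepsilon=1$ and $\theta=e^{-CK}$. After summing over $w$, it contributes $\lesssim m\cE$. The second part contributes $\lesssim\langle v^2\rangle M^2/m^2\le CuM^2/m^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_local}]
Let $z=x+1$ with $x\in J_r$, and consider the states with edge $e\in\{z,z+1\}$ and direction $\sigma$. The conditional density of $g(z+1)$ in \eqref{eq_density} is $f=V_{e,\sigma}^2/\|V_{e,\sigma}\|^2$, where the norm is that of $\ell^2(\gamma)$. We have $t\log t-t+1\le C(1+\log_+t)(\sqrt t-1)^2$ for $t\ge0$, and $f\le1/\gamma$. Hence
\[
\kappa_z\le C\sum_a\gamma(a)(1+a^2)\big(\sqrt{f(a)}-1\big)^2.
\]
Furthermore,
\[
\|V_{e,\sigma}\|^2\sum_a\gamma(a)\big(\sqrt{f(a)}-1\big)^2\le2\,\mathrm{Var}_\gamma(V_{e,\sigma}).
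\]
Let $\Gamma=\max(|g(z)|,|g(z+1)|)$. We use these bounds when $|g(z)|\le K$, separating the terms with $|a|>K$, and we use \eqref{eq_kappa} when $|g(z)|>K$. This yields
\[
\cI_z(I_r)\lesssim\sum_{e\in\{z,z+1\},\,\sigma}\langle\mathrm{Var}_\gamma(V_{e,\sigma})\rangle+\G\big(\Gamma^3;\ \Gamma>K,\ e\in\{z,z+1\},\ h(x)\in I_r\big).
\]
We now sum over $z$. By Lemma \ref{lem_one}, the first term gives
\[
\lesssim m(m+M^2)\,\cD(Q_{r+1})+Ru\frac{M^2}{m^2}\lesssim u^{1-\delta}\,\cD(Q_{r+1})+Ru^{1/2+2\delta}.
\]
In the second term, the part where $\Gamma>M$ is negligible. We split the rest according to $\lambda\le\Gamma<2\lambda$ with $\lambda=2^iK\le M$. By Lemma \ref{lem_tail}(i), each of these $O(\log u)$ parts gives $\lesssim\lambda^3L_\lambda^3\,\cD(Q_{r+1})\lesssim u^{3/4}\,\cD(Q_{r+1})$, which ends the proof.
\end{proof}

\section{Flatness of the local times: proof of Theorems \ref{thm_main}, \ref{thm_local} and \ref{thm_RK}}\label{sec_conclusion}

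By \eqref{eq_DI} and Proposition \ref{prop_local}, for $r\le r_0-2$ we have
\[
\cI(Q_r)\lesssim u^{-\delta}\,\cI(Q_{r+2})+Ru^{1/2+2\delta}.
\]
In addition, \eqref{eq_kappa} and Proposition \ref{prop_regular} give $\cI(Q_{r_0})\le CRuM^3$. Iterating $r_0/2\ge2/\delta$ times, we obtain that for $u$ large enough
\begin{equation}\label{eq_final}
\cI(Q_0)\le Ru^{1/2+3\delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_RK}]
We first bound the entropy of the profile at time $\tau$. Choose $x_0\in[-2R,-R]$ so that $\cI_{x_0}(I_0)\le\cI(Q_0)/R$. Take a function with values in $[0,1]$ and Lipschitz constant $C/u$, equal to $1$ on $[-2R,2R]\times[4u,6u]$ and to $0$ outside $[-\frac52R,\frac52R]\times[\frac72u,\frac{13}2u]$. Let $\omega$ be its product with $\1_{\{y\ge x_0\}}$. As in the proof of \eqref{eq_DI}, $\cR(\omega)$ is at most $Cu^{-1}\cI(Q_0)+\cI_{x_0}(I_0)$ plus a negligible term. Since $R\ge u$, Proposition \ref{prop_entropy}(ii) and \eqref{eq_final} yield
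\[
\E(\cS(s_\tau))\le CRu^{-1/2+3\delta}.
\]

From now on, $h$, $g$ and $\zeta^y$ are evaluated at time $\tau$. The law of $s_\tau$ is the restriction of $\G_{x_0}$ to $\{h(x_0)=5u\}$. Hence \eqref{eq_density} holds under $\PP$ for every $y\ge x_0$. Let $Y$ be the first $y\in[x_0,R]$ with $h(y)\notin[4u,6u]$, and $Y=R+1$ if there is none. For $y\ge x_0$, the indicator of $\{y<Y\}$ is a function of $h^y$ and is at most $\omega_y$. As $\zeta^y$ has a nonnegative conditional mean,
\begin{equation}\label{eq_line}
\E\Big(\sum_{y=x_0}^{Y-1}\zeta^y\Big)\le CRu^{-1/2+3\delta}.
\end{equation}

Let $\Sigma=\sum_{y=x_0}^{Y-1}g(y+1)$ and $\theta=u^{-1/4}$. By \eqref{eq_density}, the conditional mean of $e^{\pm\theta g(y+1)-\zeta^y}$ is at most $\sum_a\gamma(a)e^{\theta a}\le e^{C\theta^2}$. Therefore
\[
\E\exp\Big(\theta|\Sigma|-\sum_{y=x_0}^{Y-1}\zeta^y\Big)\le2e^{CR\theta^2}.
\]
Jensen's inequality and \eqref{eq_line} give $\E|\Sigma|\le CRu^{-1/4+3\delta}\le Cu^{1-\delta}$. If $Y\le R$, then $|\Sigma|\ge u-1$. Thus $\PP(Y\le R)\le Cu^{-\delta}$, which is (i).

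For (ii), we replace the $g(y+1)$ with $y\ge Y$ by independent variables of law $\gamma$. This changes the increments in $[x_0,R]$ with probability at most $Cu^{-\delta}$. By the chain rule and convexity, the relative entropy with respect to $\gamma^{\otimes L}$ of the $L$ modified increments following $y$ is at most $\sum_{i=y}^{y+L-1}\E(\zeta^i\1_{\{i<Y\}})$. By \eqref{eq_line}, its average over $y$ is at most $CLu^{-1/2+3\delta}\le Cu^{-\delta}$. Pinsker's inequality ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
On the event of Theorem \ref{thm_RK}(i), we have $\tau\ge4u(2R+1)>uR$, hence $h_{uR}(y)\le6u$ for all $|y|\le R$. Since $uR\le N$, we deduce that the walk on $\Z$ satisfies
\[
\PP\Big(\max_{|y|\le R}\ell(uR,y)>6u\Big)\le Cu^{-\delta}.
\]
By the Borel-Cantelli lemma, almost surely this event occurs for finitely many $u$ among the powers of $2$. We choose $\delta$ so that $\nu':=(5/4-4\delta)/(9/4-4\delta)>\nu$. Given $n$, let $u$ be the smallest power of $2$ with $uR\ge n$. Then $u\le Cn^{1-\nu'}$ and $R\ge cn^{\nu'}$. Almost surely, for $n$ large enough and $|y|\le n^\nu$, we thus have $\ell(n,y)\le6u\le n^{1-\nu}$.
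\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $0\le\nu<\nu'<5/9$. By Theorem \ref{thm_local} applied with $\nu'$, almost surely for $n$ large enough, the number of $k<n$ with $|X_k|\le n^\nu$ is at most $(2n^\nu+1)n^{1-\nu'}=o(n)$. This proves the first assertion, and the bound on $\max_{k\le n}|X_k|$ follows. Applying the first assertion with $\nu'$ shows that $n^{-1-2\nu}\sum_{k<n}X_k^2$ tends to $+\infty$ almost surely, and Fatou's lemma gives the last one.
\end{proof}

\end{document}
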